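\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The Scenery Flow in Smooth Ergodic Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the scenery of an ergodic measure of a smooth map is, at almost all scales, a product along the Oseledets splitting. No hyperbolicity, domination or separation is assumed, and all ergodic measures on self-affine sets are covered. For hyperbolic measures with simple, non-arithmetic spectrum we find the limiting law of the scenery and deduce a projection theorem in every dimension.
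\end{abstract}

\setlength{\parskip}{0.3cm} \setlength{\parindent}{0cm}

\section{Introduction}

Magnifying a measure about a typical point has become one of the main methods of fractal geometry. It underlies Furstenberg's work on dimension conservation and the projection theorems of Hochman and Shmerkin \cite{Fur,Hoch,HS}. To apply the method one has to know the scenery of the measure in question. Conformal dynamics carries small balls to large ones, and here much is known even when there are overlaps \cite{BKPW}. Non-conformal dynamics carries small balls to thin ellipsoids, and the scenery has been described only for special self-affine measures.

Kempton \cite{Kem} treated separated planar Bernoulli measures with positive matrices and absolutely continuous projections. He showed that their scenery consists of products of Lebesgue measure with a slice, and asked for a more general theory. Fibred or product sceneries have also been found for carpets \cite{FFS,BKPW,Pyo2} and for further dominated planar systems \cite{Pyo1}. In higher dimensions, and for nonlinear maps, the information available is at the level of dimension, see \cite{LPTX,LPZ}. The basic result of this kind is the theorem of Barreira, Pesin and Schmeling \cite{BPS}: on balls of radius $r$, a hyperbolic measure is the product of its stable and unstable conditional measures up to errors of size $r^{\pm\epsilon}$. Such errors are far too large to be compatible with weak convergence of magnified measures.

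In this article we show that product structure is a general law. Our main result, Theorem \ref{Product}, says that for every ergodic measure of a $C^{1+\alpha}$ diffeomorphism, in any dimension, all tangent distributions at almost every point are carried by measures which are exact products along the full Oseledets splitting. Zero and repeated exponents are allowed. The theorem applies equally to ergodic measures on self-affine sets with arbitrary overlaps and to stationary measures of random maps. It holds in probability for $C^1$ maps, where Pesin theory is not available. The proof rests on a convexity property of entropy. The conclusion is analogous to the product lemma of Einsiedler and Katok \cite{EK}, but it requires only a single map.

We then determine the factors. For a hyperbolic measure of a $C^2$ diffeomorphism with simple spectrum, each factor has a limiting law whose dimension is the corresponding Ledrappier--Young partial dimension. Under a non-arithmeticity condition the factors are independent, so that the scenery converges in law (Theorem \ref{Full}). It follows that every $C^1$ map to $\R^k$ in general position with respect to the Oseledets directions preserves information dimension as far as $k$ allows (Theorem \ref{Projection}). This gives an explicit criterion for a conclusion which is classical for prevalent maps \cite{HK}. These last two theorems concern a random point and a random scale, and we do not prove pointwise versions of them.

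\subsection{The Space of Sceneries}

We use the extended sceneries of \cite{Hoch}, which live on all of $\R^d$. Balls $B(x,r)$ are open. Fix a continuous, radially non-increasing function $\chi$ which equals $1$ on $\overline B(0,1)$ and vanishes outside $B(0,2)$. Let $\M=\M(\R^d)$ be the space of Radon measures on $\R^d$ with $0$ in their support, proportional measures being identified. Normalising by $\int\chi\,d\nu=1$ and using the vague topology makes $\M$ a Polish space, and we fix a metric $\dist\le1$ on it. The group $GL_d(\R)$ acts continuously on $\M$ by push-forward, written $G\nu$. A nonzero number $c$ acts as the matrix $cI$, so $e^t\nu$ always denotes a dilation of $\nu$.

For a Radon measure $\rho$ and $x\in\supp\rho$, let $\rho_{x,t}\in\M$ be the image of $\rho$ under $y\mapsto e^t(y-x)$. The family $(\rho_{x,t})_{t\geq0}$ is the {\it scenery} of $\rho$ at $x$. A {\it tangent distribution} at $x$ is a weak accumulation point of $\frac1T\int_0^T\delta_{\rho_{x,t}}\,dt$ as $T\to\infty$.

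\section{A First Example}\label{Example}

We explain the mechanism on the Przytycki--Urba\'nski carpets, which are also the opening example of \cite{Kem}. This section is motivation only, and no proof depends on it. For $\lambda\in(\frac12,1)$ consider the maps
\[
T_0(x,y)=\Big(\lambda x,\frac y3\Big),\qquad T_1(x,y)=\Big(\lambda x+1-\lambda,\frac{y+2}3\Big),
\]
and let $\mu$ be the self-affine measure with equal weights. Let $H(a,b)$ be the entropy of $\mu$ for a grid of $e^{-a}\times e^{-b}$ rectangles, and put
\[
\psi(s)=\frac1T\int_0^TH\big(t+s\log(1/\lambda),\,t+s\log3\big)\,dt .
\]

{\bf Observation 1:} By self-affinity, $\psi(n)=\psi(0)+n\log2+O(1)$. Thus the dynamics forces $\psi$ to be almost linear.

{\bf Observation 2:} Entropy is submodular. After smoothing the grid and averaging over $t$, this makes $\psi$ almost convex. This holds for any measure at all.

{\bf Observation 3:} The second derivative of the smoothed $\psi$ measures the dependence between the two coordinates inside a typical small rectangle.

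A convex function which stays near a linear one is linear, so there can be no such dependence. We have used nothing about the Bernoulli convolution onto which $\mu$ projects. Indeed Theorem \ref{Product} shows, for every $\lambda$ and every ergodic measure on this carpet, that typical tangent distributions are carried by products of a horizontal and a vertical measure.

\subsection{A Comment on Arithmetic}

The factors of a product scenery are themselves random, and they need not be independent of each other. Let $\rho$ be the natural measure on the middle-half Cantor set. Then $\rho\times\rho$ is invariant for a linear horseshoe, and the two factors of its scenery remain in phase modulo $\log4$. This affects projections: $\rho\times\rho$ has dimension $1$, while its image under $(x,y)\mapsto x+y$ has dimension $\frac34$. The arithmetic hypothesis in our later theorems therefore cannot be dropped.

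\section{Stationary Systems and the Oseledets Splitting}

For each $a$ in a finite alphabet let $K_a\subset\R^d$ be compact, and let $f_a$ be a $C^1$ diffeomorphism from a neighbourhood of $K_a$ onto an open subset of $\R^d$. Let $\sigma$ be the left shift on the compact space
\[
\Omega=\{\omega=(x_n,a_n)_{n\in\mathbb Z}:\ x_n\in K_{a_n},\ x_{n+1}=f_{a_n}(x_n)\}.
\]
A {\it system} consists of these data together with an ergodic $\sigma$-invariant probability measure $m$. It is $C^{1+\alpha}$ if each $Df_a$ is H\"older continuous. We study the law $\mu$ of $x_0$. There are three main examples.

\begin{enumerate}
\item Let $\mu$ be an ergodic measure of a diffeomorphism $f$ of a compact manifold. Cut the manifold into finitely many Borel pieces whose closures lie in charts, and place the charts disjointly in $\R^d$. The letter $a_n$ records the pieces containing $f^nx$ and $f^{n+1}x$. We identify $\omega$ with $x$ and $m$ with $\mu$. Local diffeomorphisms are included by passing to the natural extension.
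\item Let $\mu$ be the projection of an ergodic shift-invariant measure to the attractor $E$ of invertible contractions $T_a$, affine or merely $C^1$. Take $K_a=T_a(E)$ and $f_a=T_a^{-1}$. The sets $K_a$ may overlap in any way.
\item Let $\mu$ be an ergodic stationary measure of a finitely supported random walk by diffeomorphisms of a compact manifold, for instance a Furstenberg measure. Take $m$ to be the law of the two-sided stationary chain, read in charts.
\end{enumerate}

For $n\in\mathbb Z$ let $D_n(\omega)$ be the derivative at $x_0$ of the composition of maps $f_a^{\pm1}$ which takes $x_0$ to $x_n$. Let $\lambda_1\geq\dots\geq\lambda_d$ be the Lyapunov exponents of this cocycle and put $\Lambda=\diag(\lambda_i)$. We call the eigenspaces of $\Lambda$ {\it blocks}. A {\it frame} is a measurable map $A:\Omega\to GL_d(\R)$ such that $A(\omega)$ sends each Oseledets space at $\omega$ to the block with the same exponent. Writing $[G]=\log\max(\|G\|,\|G^{-1}\|)$, Oseledets' theorem gives, almost surely,
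\begin{equation}\label{Osel}
[D_n(\omega)A(\omega)^{-1}e^{-n\Lambda}]=o(|n|)\qquad\text{as }n\to\pm\infty .
\end{equation}
Let $\Pi\subset\M$ be the set of measures which are products of measures on the blocks. It is closed and invariant under $e^{s\Lambda}$, and the factors of $\nu\in\Pi$ depend continuously on $\nu$.

The spectrum is {\it simple} if the $\lambda_i$ are distinct. In this case let $e_i(\omega)$ be the $i$th column of $A(\omega)^{-1}$, and define $r=(r_1,\dots,r_d)$ by
\[
D_1(\omega)e_i(\omega)=\pm e^{r_i(\omega)}e_i(\sigma\omega).
\]
A function from $\Omega$ to the unit circle is a {\it coboundary} if it equals $(u\circ\sigma)/u$ almost everywhere, for a measurable $u$ with $|u|=1$.

{\bf Non-Arithmeticity Condition:} The spectrum is simple, and the only $\theta\in\R^d$ with $\sum\theta_i=0$ for which $e^{\mathrm i\langle\theta,r\rangle}$ is a coboundary is $\theta=0$.

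This condition does not depend on the frame. It is not needed until Section \ref{Rescaling}.

\section{Gaussian Smoothing and Convexity}

There is no dynamics in this section. The letter $C$ denotes constants depending only on $d$, and $Z$ is a standard Gaussian vector independent of everything else. We first record that sceneries are uniformly tight. Let
\[
\K_c=\{\nu\in\M:\ \nu(B(0,2^n))\le c\,8^{dn}\,\nu(\overline B(0,2^{-n}))\text{ for all }n\geq0\}.
\]

\begin{lemma}\label{Tight}
Each $\K_c$ is compact. For every probability measure $\rho$ and every $t$ we have $\rho\{x:\rho_{x,t}\notin\K_c\}\le C/c$.
\end{lemma}

\begin{proof}
The defining inequalities pass to vague limits. They also bound the normalised mass of each ball about $0$ from above and below, and this gives compactness. If $\Q$ is a grid of cubes of diameter $r\le R$, and $\Q(x)$ is the cube containing $x$, then
\begin{equation}\label{Doubling}
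\int\frac{\rho(B(x,R))}{\rho(\Q(x))}\,d\rho(x)\le\sum_{I\in\Q}\rho\big(I+B(0,R)\big)\le C(R/r)^d .
\end{equation}
Take $R=2^ne^{-t}$ and $r=2^{-n}e^{-t}$, apply Markov's inequality and sum over $n$.
\end{proof}

For $\nu\in\M$ of polynomial growth put
\[
\Phi_\nu(z)=\log\int e^{\langle z,v\rangle-|v|^2/2}\,d\nu(v),\qquad
b(\nu)=\sum_{i,j}(\lambda_i-\lambda_j)^2\,\E\big[(\partial_i\partial_j\Phi_\nu(Z))^2\big].
\]
The function $\Phi_\nu$ is smooth and convex, and is defined up to an additive constant. The quantity $b$ detects the failure of product structure.

\begin{lemma}\label{Detect}
For all $c,\epsilon>0$ there is $b_0>0$ such that $b(e^{s\Lambda}\nu)\geq b_0$ whenever $|s|\le1$, $\nu\in\K_c$ and $\dist(\nu,\Pi)\geq\epsilon$.
\end{lemma}

\begin{proof}
The pairs $(s,\nu)$ in question form a compact set. On this set the growth of $e^{s\Lambda}\nu$ is uniformly polynomial, so the derivatives of $\Phi_{e^{s\Lambda}\nu}$ at each point vary continuously. By Fatou's lemma $b(e^{s\Lambda}\nu)$ is lower semicontinuous, so it suffices to show that $b(\nu')=0$ implies $\nu'\in\Pi$. If $b(\nu')=0$ then the Hessian of $\Phi_{\nu'}$ is everywhere block diagonal. Hence the Laplace transform of $e^{-|v|^2/2}d\nu'(v)$ factorises over the blocks. This measure is therefore a product, and so is $\nu'$.
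\end{proof}

For a bounded random vector $U$, let $h(U)$ be the differential entropy of $U+Z$. We write $H$ for Shannon entropy.

\begin{lemma}\label{BiLip}
If $\Q$ is a grid of cubes of diameter $\frac12$ then $|h(U)-H(\Q(U))|\le C$. Consequently, if $U'$ is the image of $U$ under a $\kappa$-bi-Lipschitz map, then $|h(U)-h(U')|\le C(1+\log\kappa)$.
\end{lemma}

\begin{proof}
The differential entropy of $U+Z$ given $\Q(U)$ is bounded above and below. Hence $h(U)$ is within $C$ of the mutual information $H(\Q(U))-H(\Q(U)\mid U+Z)$. The last term is bounded, since the lattice vector joining $\Q(U)$ to $\Q(U+Z)$ has bounded second moment. For the second statement, note that each of $\Q(U)$ and $\Q(U')$ determines the other up to $C\kappa^d$ choices.
\end{proof}

We can now make Observations 2 and 3 precise. The derivative formulae in the proof are known in information theory, see \cite{PP}. The point is that averaging over scales removes the one term of indefinite sign. Put $C_0=\sum|\lambda_i|$.

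\begin{prop}\label{Convex}
Let $X$ be a bounded random vector with law $\rho$, and let $\psi(s)=\frac1T\int_0^Th(e^te^{s\Lambda}X)\,dt$. Then for all $s\in\R$ we have $|\psi'(s)|\le C_0$ and
\[
\psi''(s)\geq\frac1T\int_0^T\!\!\int b(e^{s\Lambda}\rho_{x,t})\,d\rho(x)\,dt-\frac{C_0^2}T .
\]
\end{prop}

\begin{proof}
For $u\in\R^d$ let $G=\diag(e^{u_i})$, $\tau_i=e^{-2u_i}$ and $F(u)=h(GX)$. Let $p$ be the density of $X+G^{-1}Z$ and let $l=\log p$. Subscripts on $l$, $p$ and $F$ denote partial derivatives. The derivatives of $l$ grow at most linearly, which justifies the integrations by parts below.

We have $F=-\int p\,l+\sum u_i$ and $\partial_{\tau_j}p=\frac12p_{jj}$. Therefore
\[
F_i=1-\tau_iJ_i,\qquad\text{where }J_i=\int p\,l_i^2 .
\]
Since $-\sqrt{\tau_i}\,l_i$ is a conditional expectation of $Z_i$, we get $0\le F_i\le1$. This proves the bound on $\psi'$. Next, $\partial_{\tau_j}l=\frac12(l_{jj}+l_j^2)$ gives
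\[
\partial_{\tau_j}J_i=\int p\,(l_{ij}^2+2l_il_{ijj}+2l_il_jl_{ij})=-\int p\,l_{ij}^2 ,
\]
where we integrated the last term by parts using $p\,l_j=p_j$. For each $x\in\supp\rho$, the function $z\mapsto l(x+G^{-1}z)$ equals $\Phi_{G\rho_{x,0}}(z)-|z|^2/2$ up to a constant. Hence, for $i\neq j$,
\[
F_{ij}=-2\tau_i\tau_j\int p\,l_{ij}^2=-2\int\E\big[(\partial_i\partial_j\Phi_{G\rho_{x,0}}(Z))^2\big]\,d\rho(x).
\]
Now set $u_i=t+s\lambda_i$. Then
\begin{align*}
\partial_s^2F=\sum_{i,j}\lambda_i\lambda_jF_{ij}
&=\sum_i\lambda_i^2\sum_jF_{ij}-\frac12\sum_{i,j}(\lambda_i-\lambda_j)^2F_{ij}\\
&=\partial_t\sum_i\lambda_i^2F_i+\int b(e^{s\Lambda}\rho_{x,t})\,d\rho(x).
\end{align*}
Averaging over $t\in[0,T]$ and using $0\le F_i\le1$ completes the proof.
\end{proof}

Finally we need to know that conditioning on a moderately rare event does not change the scenery. For a related use of relative entropy see \cite{BKPW}.

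\begin{lemma}\label{Compare}
Let $\eta$ and $\rho_T$ be compactly supported probability measures with $\supp\rho_T\subset\supp\eta$, where $T\to\infty$ along a sequence. Suppose that
\[
\rho_T(B(x,e^{-T}))\le e^{o(T)}\eta(B(x,e^{-T}))
\]
uniformly for $\rho_T$-almost every $x$. If $x$ has law $\rho_T$ and $t$ is independent and uniform in $[0,T]$, then $\dist((\rho_T)_{x,t},\eta_{x,t})\to0$ in probability.
\end{lemma}

\begin{proof}
Write $\rho=\rho_T$, and let $X,X'$ have laws $\rho,\eta$. Let $k(t)\geq0$ be the relative entropy of the law of $e^tX+Z$ with respect to that of $e^tX'+Z$. The density of $e^TX'+Z$ at $e^Tx+z$ is at least $C^{-1}e^{-(|z|+1)^2/2}\eta(B(x,e^{-T}))$. Together with Lemma \ref{BiLip} this gives
\[
k(T)\le\int\log\frac{\rho(B(x,e^{-T}))}{\eta(B(x,e^{-T}))}\,d\rho(x)+C\le o(T).
\]
For two solutions of $\partial_\tau p=\frac12\Delta p$ one has $\partial_\tau\int p\log(p/q)=-\frac12\int p\,|\nabla\log(p/q)|^2$, see \cite{Ver}. With $\tau=e^{-2t}$ this reads
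\[
k'(t)=\int\mathcal D(\rho_{x,t},\eta_{x,t})\,d\rho(x),\qquad\mathcal D(\nu,\nu')=\E|\nabla\Phi_\nu(Z)-\nabla\Phi_{\nu'}(Z)|^2 .
\]
Thus $\mathcal D(\rho_{x,t},\eta_{x,t})\to0$ in probability.

By Lemma \ref{Tight} it remains to check that $\nu_n\to\nu$ in $\K_c$ and $\mathcal D(\nu_n,\nu_n')\to0$ imply $\nu_n'\to\nu$. In this situation $\nabla\Phi_{\nu_n'}\to\nabla\Phi_\nu$ in $L^2_{loc}$. So $\Phi_{\nu_n'}\to\Phi_\nu$ in $L^2_{loc}$ up to additive constants, and by convexity the convergence is locally uniform. By the continuity theorem for Laplace transforms, suitable multiples of $e^{-|v|^2/2}d\nu_n'$ converge weakly to $e^{-|v|^2/2}d\nu$, as required.
\end{proof}

\begin{cor}\label{Compare2}
Let $\rho$ be a probability measure and $\eta$ a Radon measure. Suppose that $\rho(B(x,e^{-T}))\le e^{o(T)}\eta(B(x,e^{-T}))$ for $\rho$-almost every $x$, not necessarily uniformly. Then the conclusion of Lemma \ref{Compare} holds with $\rho_T=\rho$.
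\end{cor}

\begin{proof}
By Egorov's theorem, restrict $\rho$ to a compact set of nearly full measure on which the hypothesis is uniform. Compare this restriction with each of $\rho$ and $\eta$, cut off outside a large ball. The cut-off does not affect sceneries asymptotically.
\end{proof}

\section{The Product Structure}

The following is our main theorem.

\begin{theorem}\label{Product}
For any system and any frame,
\[
\beta_T(\omega):=\frac1T\int_0^T\dist\big(A(\omega)\mu_{x_0,t},\Pi\big)\,dt\longrightarrow0
\]
in probability as $T\to\infty$. If the system is $C^{1+\alpha}$ then the convergence holds almost surely. In that case, for almost every $\omega$, every tangent distribution of $\mu$ at $x_0$ is carried by measures which are products along the Oseledets splitting at $\omega$.
\end{theorem}

The idea is to follow the function $\psi$ of Proposition \ref{Convex} along an orbit. Its slope is bounded and essentially never decreases. It increases by a definite amount whenever the orbit visits a point whose scenery is not a product, so such visits must be rare. This is similar in spirit to Ledrappier's invariance principle \cite{Led}.

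\begin{proof}
By \eqref{Osel} and Egorov's theorem there are sets $\Omega_0$, of measure arbitrarily close to $1$, on which
\[
[A(\omega)]\le K,\qquad[D_n(\omega)A(\omega)^{-1}e^{-n\Lambda}]\le\eta_{|n|}|n|\quad(n\neq0),
\]
for some constant $K$ and some sequence $\eta_n$ decreasing to $0$. Fix such a set and $\epsilon>0$, and let $E_T=\{\omega\in\Omega_0:\beta_T(\omega)>\epsilon\}$.

We assume that $m(E_T)\geq\delta_T$ along a sequence $T\to\infty$, and derive a contradiction. Here $\delta_T$ is a positive constant in the $C^1$ case, and $\delta_T=T^{-1/3}$ in the $C^{1+\alpha}$ case. This will prove the theorem. For the almost sure statement, apply the Borel--Cantelli lemma along $T=2^n$ and use $\beta_T\le2\beta_{2^n}$ for $2^{n-1}\le T\le2^n$.

Choose $c$ so that the bound in Lemma \ref{Tight} is at most $\epsilon/8$. Let $b_0$ be given by Lemma \ref{Detect} for $c$ and $\epsilon/3$, and put $\kappa=b_0\epsilon/4$. Fix an integer $M$ with $(M-1)\kappa>4C_0$, and a large integer $L$ to be specified in Step 4.

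{\bf Step 1: a bundle of orbits with $M$ bad times.} Let $N=\lceil2M/\delta_T\rceil$. The number of visits to $E_T$ at times $L,2L,\dots,NL$ has mean at least $2M$ and is at most $N$. It is therefore at least $M$ with probability at least $1/N$. Hence there are $n_1<\dots<n_M$ among these times such that
\[
m\Big(\bigcap_j\sigma^{-n_j}E_T\Big)\geq N^{-M-1}.
\]
Let $\Theta=2+\sup\|D_1^{\pm1}\|$. Choose $r>0$ so that each $f_a$ is defined on the closed $r$-neighbourhood of $K_a$, and $Df_a$ varies there by at most $\Theta^{-4NL}$ over distances $r$. In the $C^1$ case $N$ and $r$ do not depend on $T$. In the H\"older case we can take $\log(1/r)=O(N)$.

Partition the above intersection according to the letters $a_n$ and the cubes of diameter $r$ containing $x_n$, for $0\le n\le NL$, and according to the matrices $A(\sigma^{n_j}\omega)$ to within $1/T$. There are $\exp O(N^2+\log T)=e^{o(T)}$ atoms, so one of them, $F$, has $m(F)\geq e^{-o(T)}$.

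Fix $\omega^*\in F$ and put $A_j=A(\sigma^{n_j}\omega^*)$. Let $X_j$ be the random vector $x_{n_j}$ under $m(\cdot\mid F)$, let $\rho_j$ be its law, and put
\[
\psi_j(s)=\frac1T\int_0^Th(e^te^{s\Lambda}A_jX_j)\,dt .
\]

{\bf Step 2: the slope increases at each bad time.} Choose $\omega$ from $m(\cdot\mid F)$ and $t$ uniformly in $[0,T]$. Since $\sigma^{n_j}F\subset E_T$, the measure $A(\sigma^{n_j}\omega)\mu_{X_j,t}$ is at distance more than $\epsilon/2$ from $\Pi$ with probability at least $\epsilon/2$.

By stationarity $\rho_j\le\mu/m(F)$, so Lemma \ref{Compare} applies. Together with tightness and the continuity of the $GL_d(\R)$ action, it shows that the distance from the above measure to
\[
A_j(\rho_j)_{X_j,t}=(A_j\rho_j)_{A_jX_j,t}
\]
tends to $0$ in probability. For large $T$ the latter measure therefore lies in $\K_c$, at distance at least $\epsilon/3$ from $\Pi$, with probability at least $\epsilon/4$. By Lemma \ref{Detect} and Proposition \ref{Convex} we have $\psi_j''\geq\kappa-C_0^2/T$ on $[-1,1]$. Thus for large $T$,
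\begin{equation}\label{Kink}
\psi_j'(1)\geq\psi_j'(-1)+\kappa .
\end{equation}

{\bf Step 3: consecutive functions match.} Let $\ell=n_{j+1}-n_j$, so that $L\le\ell\le NL$, and let $D=D_\ell(\sigma^{n_j}\omega^*)$. For $\omega,\omega'\in F$, integrating derivatives along segments gives
\[
X_{j+1}(\omega)-X_{j+1}(\omega')=\widetilde D\,\big(X_j(\omega)-X_j(\omega')\big),
\]
where $\widetilde D$ is a product of $\ell$ matrices, each within $\Theta^{-4NL}$ of the corresponding factor of $D$. It follows that
\[
\|\widetilde D-D\|\,\|D^{-1}\|\le\ell\,\Theta^{2\ell-4NL}\le\tfrac12 .
\]
So $X_{j+1}$ is a $2$-bi-Lipschitz image of $DX_j$, and $D^{-1}X_{j+1}$ is a $2$-bi-Lipschitz image of $X_j$.

Both $\sigma^{n_j}\omega^*$ and $\sigma^{n_{j+1}}\omega^*$ lie in $\Omega_0$. Hence $D=Ge^{\ell\Lambda}A_j$ and $D^{-1}=G'e^{-\ell\Lambda}A_{j+1}$ with $[G],[G']\le\eta_L\ell$. Lemma \ref{BiLip} now gives
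\begin{equation}\label{Match}
|\psi_j(\ell)-\psi_{j+1}(0)|+|\psi_j(0)-\psi_{j+1}(-\ell)|\le C(1+K+\eta_L\ell).
\end{equation}

{\bf Step 4: the contradiction.} We have $|\psi_j'|\le C_0$, $\psi_j''\geq-C_0^2/T$ and $\ell=o(T)$. Therefore
\begin{align*}
\psi_j'(1)&\le\frac{\psi_j(\ell)-\psi_j(0)}\ell+\frac{2C_0}L+o(1),\\
\frac{\psi_{j+1}(0)-\psi_{j+1}(-\ell)}\ell&\le\psi_{j+1}'(-1)+\frac{2C_0}L+o(1).
\end{align*}
By \eqref{Match} the two quotients differ by at most $C((1+K)/L+\eta_L)$. So if $L$ was chosen large enough, then $\psi_j'(1)\le\psi_{j+1}'(-1)+\kappa/2$ for large $T$. Combining this with \eqref{Kink} and summing over $j$ gives
\[
\psi_M'(-1)-\psi_1'(-1)\geq(M-1)\kappa/2>2C_0 .
\]
This contradicts $|\psi_j'|\le C_0$.
\end{proof}

\section{Rescaling the Factors Separately}\label{Rescaling}

From now on the spectrum is simple. Choose independently $\omega$ according to $m$, a scale $t$ uniformly in $[0,T]$, and a diagonal matrix $R$ of uniform signs. The signs are needed because Oseledets directions have no preferred orientation. Let $\widehat Q_T$ and $Q_T$ be the laws of
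\[
(\omega,\mu_{x_0,t})\qquad\text{and}\qquad(\omega,RA(\omega)\mu_{x_0,t}).
\]
They are tight by Lemma \ref{Tight}. Their first marginal is fixed, so by Lusin's theorem weak convergence extends to bounded test functions which are measurable in $\omega$ and continuous in the second variable. We use this fact freely. In particular each limit $Q$ of $Q_T$ is obtained from a limit $\widehat Q$ of $\widehat Q_T$ by applying $RA(\omega)$.

Both limits are invariant under $(\omega,\nu)\mapsto(\omega,e^t\nu)$. By Theorem \ref{Product}, under $Q$ we have $\nu=\nu_1\times\dots\times\nu_d$ almost surely, with $\nu_i\in\M(\R)$. We show that the factors can be dilated one at a time. The following lemma is a form of the ergodicity criterion of \cite{LL}.

\begin{lemma}\label{Rokhlin}
Let $\R^k$ act continuously on a Polish space $Y$, preserving a probability measure $P$. Let $g:\Omega\to\R^k$ be measurable, and suppose that $e^{\mathrm i\langle\theta,g\rangle}$ is a coboundary only for $\theta=0$. Then each $u\in L^2(m\times P)$ which is invariant under $(\omega,y)\mapsto(\sigma\omega,g(\omega)y)$ is an $\R^k$-invariant function of $y$ alone.
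\end{lemma}

\begin{proof}
By the spectral theorem, $L^2(P)$ is a direct sum of spaces $L^2(\R^k,\varsigma_n)$ on which $s\in\R^k$ acts as multiplication by $e^{\mathrm i\langle\theta,s\rangle}$. The components of $u$ satisfy $e^{\mathrm i\langle\theta,g(\omega)\rangle}u_n(\sigma\omega,\theta)=u_n(\omega,\theta)$. For $\varsigma_n$-almost every $\theta$, ergodicity shows that $|u_n(\cdot,\theta)|$ is constant. By hypothesis this constant is $0$ if $\theta\neq0$. If $\theta=0$ then $u_n(\cdot,\theta)$ is itself constant.
\end{proof}

\begin{theorem}\label{Diagonal}
For any $C^1$ system satisfying the non-arithmeticity condition, each limit of $Q_T$ has the form $m\times P$, where $P$ is carried by $\Pi$ and is invariant under all invertible diagonal matrices.
\end{theorem}

\begin{proof}
Fix a letter $a$ of positive probability, and let $\rho$ be the law of $x_0$ given $a_0=a$. Both $\rho$ and $f_a\rho$ are bounded by a multiple of $\mu$. The measure $(f_a\rho)_{f_a(x),t}$ is the image of $\rho_{x,t}$ under
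\[
v\mapsto e^t\big(f_a(x+e^{-t}v)-f_a(x)\big).
\]
These maps are uniformly bi-Lipschitz on $\supp\rho_{x,t}$ and converge locally uniformly to $Df_a(x)$. Applying Lemma \ref{Compare} to $\rho$ and $f_a\rho$, we get $\dist(\mu_{x_1,t},D_1(\omega)\mu_{x_0,t})\to0$ in probability. Hence a limit $Q$ is invariant under
\[
(\omega,\nu_1,\dots,\nu_d)\mapsto(\sigma\omega,e^{r_1(\omega)}\nu_1,\dots,e^{r_d(\omega)}\nu_d),
\]
the signs being absorbed by $R$.

We prove by induction on $k$ that $(\omega,\nu_1,\dots,\nu_k)$ has law $m\times P^{(k)}$, where $P^{(k)}$ is invariant under the action of $\R^k$ by separate dilations. The case $k=0$ is trivial. Suppose the claim holds for some $k<d$.

Given $\omega$, the law of $\nu$ is dilation invariant. So we may compose the above map with the dilation of all factors by $e^{-r_{k+1}(\omega)}$, and $Q$ is still preserved. The resulting map fixes $\nu_{k+1}$. On $(\omega,\nu_1,\dots,\nu_k)$ it is the invertible skew product of Lemma \ref{Rokhlin} with $g=(r_i-r_{k+1})_{i\le k}$, and the hypothesis of that lemma holds by non-arithmeticity.

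For any bounded function of $\nu_{k+1}$, its conditional expectation given $(\omega,\nu_1,\dots,\nu_k)$ is invariant under this skew product. It is therefore an $\R^k$-invariant function of $(\nu_1,\dots,\nu_k)$. Hence $(\omega,\nu_1,\dots,\nu_{k+1})$ has law $m\times P^{(k+1)}$, with $P^{(k+1)}$ invariant under $\R^k$. It is also invariant under simultaneous dilation, and so under $\R^{k+1}$. This completes the induction. Invariance under signs holds by construction.
\end{proof}

\section{The Full Scenery of a Hyperbolic Measure}

In this section $f$ is a $C^2$ diffeomorphism of a closed $d$-dimensional manifold, and $\mu$ is an ergodic measure whose exponents are simple and nonzero. Let $\gamma_1,\dots,\gamma_d\in[0,1]$ be the partial dimensions of Ledrappier and Young \cite{LY2}. For $\lambda_i>0$ they are recalled in the appendix, and for $\lambda_i<0$ they are defined using $f^{-1}$. By \cite{BPS} the measure $\mu$ is exact dimensional, with
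\[
\dim\mu=\gamma_1+\dots+\gamma_d .
\]
The {\it information dimension} of a measure is the limit, when it exists, of $1/t$ times its entropy for a grid of mesh $e^{-t}$. For $\mu$ it equals $\dim\mu$, see \cite{You}.

\begin{theorem}\label{Full}
There are probability measures $P_1,\dots,P_d$ on $\M(\R)$ with the following properties.
\begin{enumerate}
\item Each $P_i$ is invariant and ergodic for the group generated by dilations and the reflection, and $P_i$-almost every measure has local dimension $\gamma_i$ at $0$.
\item Under every limit of $Q_T$, the $i$th factor has law $P_i$.
\item If the non-arithmeticity condition holds, then $Q_T\to\mu\times P$, where $P$ is the law of $\nu_1\times\dots\times\nu_d$ for independent $\nu_i$ with laws $P_i$.
\end{enumerate}
\end{theorem}

The proof uses the fact that backward iterates of a suitable unstable plaque become thin tubes along $e_i$. The next proposition is a version of the transverse measure construction of \cite{LY2}. Its proof is in the appendix.

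\begin{prop}\label{Tubes}
Let $\lambda_i>0$. There is a frame with $\lambda_i/2\le r_i\le2\lambda_i$ and $[A(f^{-n}x)]=o(n)$ almost everywhere. There are also a measurable partition $\xi$, with conditional measures $\mu^\xi_x$, and a measurable family of functions $g_x:\xi(x)\to\R$, such that for $\mu$-almost every $x$ and $\mu^\xi_x$-almost every $y$ the following hold.
\begin{enumerate}
\item[(a)] $\exp_{f^{-n}x}^{-1}(f^{-n}y)=g_x(y)\,Df^{-n}e_i(x)+O(e^{-\beta n})$ for some $\beta>\lambda_i$.
\item[(b)] $\|Df^{-n}e_i(y)\|/\|Df^{-n}e_i(x)\|$ has a positive finite limit, and $g_y$ is a nonzero multiple of $g_x-g_x(y)$.
\item[(c)] Modulo null sets, $f^{-1}\xi$ divides each atom of $\xi$ into countably many atoms. On $(f^{-1}\xi)(x)$ we have $g_{fx}\circ f=\pm e^{r_i(x)}g_x$.
\item[(d)] The measure $\tau_x=g_x\mu^\xi_x$ has lower local dimension at least $\gamma_i$ at $0$.
\end{enumerate}
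\end{prop}

\begin{proof}[Proof of Theorem \ref{Full}]
Work along a sequence $T\to\infty$ for which $\widehat Q_T\to\widehat Q$ and $Q_T\to Q$. A change of frame dilates or reflects each factor by an amount depending on the base point, and this does not alter the law of that factor. So in studying the $i$th factor we may use the frame of Proposition \ref{Tubes}, after replacing $f$ by $f^{-1}$ if $\lambda_i<0$.

{\bf Step 1: from scales to times.} Write $Df^{-n}e_i(x)=\alpha_n(x)e_i(f^{-n}x)$, and let $V_n(x)\in\M$ be the image of $\mu$ under
\[
z\mapsto\alpha_n(x)^{-1}A(f^{-n}x)(z-f^{-n}x).
\]
Given a point $y$ and $t\geq0$, write $t=\sum_{j<n}r_i(f^jy)+u$ with $x=f^ny$ and $0\le u<r_i(x)$. Then
\[
A(y)\mu_{y,t}=\pm e^uV_n(x).
\]
The map $(y,t)\mapsto(x,n,u)$ carries $d\mu\,dt$ to $d\mu\,dn\,du$ on $\{0\le u<r_i(x)\}$. By the ergodic theorem, the conditions $t\le T$ and $n\le T/\lambda_i$ differ on a set of measure $o(T)$.

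Now choose $x$ according to $\mu$ and $n$ uniformly among the integers in $[0,T/\lambda_i]$. Since $r_i$ is bounded above and below, $V_n(x)$ is tight. Along a subsequence $(x,V_n(x))$ converges in law to a pair $(x,\nu)$ with $\nu\in\Pi$. Moreover, a property of measures on $\R$ which is invariant under dilation and reflection holds almost surely for $\nu_i$ if and only if it holds almost surely for the $i$th factor under $Q$.

{\bf Step 2: moving the base point.} Choose also $x'$ according to $\mu^\xi_x$. Pass to a subsequence along which $(x,x',V_n(x),V_n(x'))$ converges in law to $(x,x',\nu,\nu')$. Then $(x',\nu')$ has the same law as $(x,\nu)$, and $x'$ and $\nu$ are independent given $x$.

The points $f^{-n}x$ and $f^{-n}x'$ both have law $\mu$, and their distance tends to $0$. By Lusin's theorem, with probability tending to $1$ they lie in the same chart piece and carry almost equal frames. Now $V_n(x')$ is the image of $V_n(x)$ under $v\mapsto G_n(v-p_n)$, where
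\[
p_n=\frac{A(f^{-n}x)(f^{-n}x'-f^{-n}x)}{\alpha_n(x)},\qquad
G_n=\frac{\alpha_n(x)}{\alpha_n(x')}A(f^{-n}x')A(f^{-n}x)^{-1}.
\]
By (a), $p_n$ tends in probability to $g_x(x')$ times the $i$th basis vector. By (b), $G_n=\pm cI+o(1)$ in probability for some $c=c(x,x')>0$. Hence, almost surely,
\begin{equation}\label{Shift}
\nu_i'\text{ is the image of }\nu_i\text{ under }v\mapsto\pm c\,(v-g_x(x')).
\end{equation}
Given $(x,\nu)$, the point $g_x(x')$ has law $\tau_x$.

{\bf Step 3: the dimension of the factors.} By (b) and (d), $\tau_x$ has lower local dimension at least $\gamma_i$ at $\tau_x$-almost every point $v$. The ratio $\nu_i(B(v,r))/\tau_x(B(v,r))$ has a finite limit at $\tau_x$-almost every $v$, so the same lower bound holds for $\nu_i$ at these points. By \eqref{Shift}, $\nu_i'$ has lower local dimension at least $\gamma_i$ at $0$. Hence so does the $i$th factor under $Q$, and this holds for every $i$.

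For the reverse inequality consider the continuous function
\[
q(\nu)=\log\frac{\int\chi(v)\,d\nu(v)}{\int\chi(ev)\,d\nu(v)}\geq0 .
\]
The integral $\int q\,d\widehat Q_T$ telescopes, and its upper limit is at most the information dimension of $\mu$. By Fatou's lemma $\int q\,d\widehat Q\le\sum\gamma_i$. By Birkhoff's theorem for the map $\nu\mapsto e\nu$, the local dimension at $0$ exists $\widehat Q$-almost surely and has mean $\int q\,d\widehat Q$. Comparing with the lower bounds for the factors, we see that the $i$th factor has local dimension exactly $\gamma_i$ at $0$, almost surely.

{\bf Step 4: the law of the factors.} Following an idea of \cite{BKPW}, we transfer the regularity of a tangent measure back to $\tau_x$. For $\eta\in\M(\R)$ put
\[
\langle\eta\rangle_S=\frac1{2S}\int_0^S(\delta_{e^t\eta}+\delta_{-e^t\eta})\,dt .
\]
The law of the $i$th factor under $Q$ is invariant under dilations and reflection. So these averages converge almost surely, as $S\to\infty$, to the ergodic component $\mathcal E(\eta)$ for this group. By Step 1 they converge also for $\nu_i'$.

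By Step 3 and \eqref{Shift}, $\nu_i$ has local dimension $\gamma_i$ at $\tau_x$-almost every point. Thus Corollary \ref{Compare2} applies with $\rho=\tau_x$ and $\eta=\nu_i$. Recentring at $g_x(x')$, and using (b) and \eqref{Shift}, we find that
\[
\langle\tau_{x'}\rangle_S\to\mathcal E(\nu_i')\quad\text{in probability}.
\]
So $\mathcal E(\nu_i')$ is a function $P^{x'}$ of $x'$ alone, and this function does not depend on the sequence of $T$.

Finally, apply Corollary \ref{Compare2} with $\eta=\tau_x$ and with $\rho$ the image under $g_x$ of $\mu^\xi_x$ conditioned on an atom of $f^{-1}\xi$. By (b) and (c), this shows that $P^{fy}=P^y$ for almost every $y$ in that atom. By ergodicity $P^y$ is almost surely a constant $P_i$. Thus the law of the $i$th factor under $Q$ has the single ergodic component $P_i$, which proves 1 and 2.

Under the non-arithmeticity condition, Theorem \ref{Diagonal} gives $Q=\mu\times P$ with $P$ invariant under diagonal matrices. The conditional law of the other factors given the $i$th is then unchanged by dilating or reflecting the $i$th. It is therefore constant, by the ergodicity of $P_i$. So the factors are independent, the limit $Q$ is unique, and 3 follows.
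\end{proof}

\subsection{Projections}

We combine Theorem \ref{Full} with the local entropy averages of \cite{HS} and a Marstrand argument for products, as in \cite{LM}.

\begin{theorem}\label{Projection}
Let $f$ and $\mu$ be as above and assume the non-arithmeticity condition. Let $1\le k\le d$, and let $\varphi$ be a $C^1$ map from the manifold to $\R^k$. Suppose that, for $\mu$-almost every $x$, any $k$ of the vectors $D\varphi(x)e_1(x),\dots,D\varphi(x)e_d(x)$ are linearly independent. Then the information dimension of $\varphi\mu$ exists and equals $\min\{k,\dim\mu\}$.
\end{theorem}

\begin{proof}
The upper bound holds because $\varphi$ is Lipschitz. For the lower bound let $0<\theta<\min\{k,\dim\mu\}$. Write $\theta=\sum\theta_i$, where each $\theta_i$ is either $0$ or lies in $(0,\gamma_i)$. By Theorem \ref{Full}, $\prod|v_i|^{-\theta_i}$ is locally $\nu$-integrable for $P$-almost every $\nu$.

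Let $L$ be a $k\times d$ matrix any $k$ of whose columns are independent. Let $G$ be diagonal, with independent entries uniform in $[1,2]$. If $S$ is a set of at most $k$ indices, then conditioning on the entries outside $S$ gives
\[
\mathbb P(|LGv|\le r)\le C_L\prod_{i\in S}\min\{1,r/|v_i|\}.
\]
The vector $(\theta_i)$ lies in $[0,1]^d$ and has sum at most $k$, so it is a convex combination of the indicator vectors of such sets. Taking a geometric mean yields $\mathbb P(|LGv|\le r)\le C_Lr^\theta\prod|v_i|^{-\theta_i}$. Integrate this against $\nu$, apply the Borel--Cantelli lemma, and use the invariance of $P$ under $G$. We find that for $P$-almost every $\nu$ and every ball $B$,
\begin{equation}\label{Marstrand}
\nu\{v\in B:|Lv|\le e^{-\ell}\}\le e^{-\theta\ell+o(\ell)}\qquad\text{as }\ell\to\infty .
\end{equation}

Define the non-negative, lower semicontinuous function
\[
\Psi_\ell(x,\nu)=-\log\frac{\nu\{v:|v|\le\frac12,\ |D\varphi(x)v|\le e^{-\ell}\}}{\nu(B(0,1))}.
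\]
Under any limit $\widehat Q$, the law of $(x,A(x)\nu)$ is at most $2^d$ times $\mu\times P$. So \eqref{Marstrand} with $L=D\varphi(x)A(x)^{-1}$, together with Fatou's lemma, gives
\begin{equation}\label{PsiBound}
\liminf_{\ell\to\infty}\frac1\ell\int\Psi_\ell\,d\widehat Q\geq\theta .
\end{equation}

Let $X$ have law $\mu$. Let $\Q_t$ be a grid of cubes of diameter $e^{-t}/2$, in $\R^d$ or $\R^k$, and put $H_t=H(\Q_t(\varphi X))$. For fixed $\ell$ and large $t$,
\[
H_{t+\ell}-H_t\geq H\big(\Q_{t+\ell}(\varphi X)\mid\Q_t(X)\big)-C'\geq\int\Psi_\ell(x,\mu_{x,t})\,d\mu(x)-C'',
\]
with $C',C''$ independent of $t$ and $\ell$. The first inequality holds because $\varphi$ is Lipschitz. The second follows by linearising $\varphi$ and using \eqref{Doubling} with Jensen's inequality.

Average over $t\in[0,T]$, along a sequence for which $H_T/T$ tends to its lower limit and $\widehat Q_T\to\widehat Q$. This gives
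\[
\ell\liminf_{T\to\infty}\frac{H_T}T\geq\int\Psi_\ell\,d\widehat Q-C''.
\]
By \eqref{PsiBound} we conclude that $\liminf H_T/T\geq\theta$.
\end{proof}

\section{Further Comments and Open Problems}

Theorem \ref{Product} holds at almost every point, whereas Theorem \ref{Full} averages over the point. The gap between them suggests the first of the following questions.

{\bf Question 1:} Under what mixing assumptions is the limit in Theorem \ref{Full} attained at almost every point? Such convergence would replace information dimension by Hausdorff dimension in Theorem \ref{Projection}.

{\bf Question 2:} Theorem \ref{Product} gives one factor for each Oseledets space. What is the law of the factor belonging to a repeated exponent, or to the exponent zero?

{\bf Question 3:} Can the almost sure convergence in Theorem \ref{Product} fail for a $C^1$ diffeomorphism?

\section{Appendix: Transverse Measures}

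We prove Proposition \ref{Tubes}. For $\lambda_j>0$ let
\[
W^j(x)=\Big\{y:\limsup_{n\to\infty}\frac1n\log d(f^{-n}x,f^{-n}y)\le-\lambda_j\Big\},
\]
and put $W^0(x)=\{x\}$ and $\lambda_0=\infty$. We use the following facts from \cite{LY2}. For almost every $x$ the set $W^j(x)$ is an immersed $j$-dimensional manifold. There are measurable partitions $\xi_j$ such that $\xi_j(x)$ is a neighbourhood of $x$ in $W^j(x)$ for almost every $x$, both $\xi_{j-1}$ and $f^{-1}\xi_j$ refine $\xi_j$, and
\begin{equation}\label{LYformula}
\int I_j\,d\mu=\lambda_1\gamma_1+\dots+\lambda_j\gamma_j,\qquad I_j(x):=-\log\mu_x^{\xi_j}\big((f^{-1}\xi_j)(x)\big).
\end{equation}
Here $\xi_0$ is the partition into points. We take $\xi=\xi_i$.

{\bf The frame.} For $j\neq i$ let $e_j$ have unit length. Normalise $e_i$ by
\[
\sum_{n\in\mathbb Z}\|Df^ne_i(x)\|\,e^{-n\lambda_i-|n|\lambda_i/2}=1 .
\]
Then $|r_i-\lambda_i|\le\lambda_i/2$. Integrable functions which differ by a measurable coboundary have equal integrals, so $\int r_i\,d\mu=\lambda_i$. The ergodic theorem now gives $\log\|e_i(f^{-n}x)\|=o(n)$. Oseledets angles are subexponential, and hence $[A(f^{-n}x)]=o(n)$.

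{\bf Proof of (a).} Let $x$ be typical and $y\in W^i(x)$. For large $n$ write
\[
v_n=\exp_{f^{-n}x}^{-1}(f^{-n}y)=\sum_jc_j(n)\,Df^{-n}e_j(x).
\]
Suppose that $|v_n|\le e^{-\beta n+o(n)}$ for some $\beta>0$. Since $v_{n+1}=Df^{-1}v_n+O(|v_n|^2)$, we have
\[
|c_j(n+1)-c_j(n)|\le e^{(\lambda_j-2\beta)n+o(n)} .
\]
If $\lambda_j<2\beta$ then $c_j(n)$ converges to a limit $c_j$, and this limit vanishes if $\lambda_j<\beta$. Summing tails when $\lambda_j<2\beta$, and initial segments otherwise, we obtain
\begin{equation}\label{Expansion}
v_n=\sum_{\beta\le\lambda_j<2\beta}c_j\,Df^{-n}e_j(x)+O(e^{-2\beta n+o(n)}).
\end{equation}
Taking $\beta=\lambda_i$ and setting $g_x(y)=c_i$ proves (a).

Clearly $g_x$ vanishes on $W^{i-1}(x)$. Conversely, if $g_x(y)=0$, then each application of \eqref{Expansion} improves $\beta$ to $\min\{2\beta,\lambda_{i-1}\}$. So $y\in W^{i-1}(x)$. When $i=1$ this uses the fact that distinct orbits cannot converge faster than every exponential.

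{\bf Proof of (b) and (c).} By (a), for $y,z\in W^i(x)$,
\[
|g_x(y)-g_x(z)|=\lim_{n\to\infty}\frac{d(f^{-n}y,f^{-n}z)}{\|Df^{-n}e_i(x)\|}.
\]
Let $y$ be typical and pick $z\in W^i(y)\setminus W^{i-1}(y)$, so that $g_y(z)\neq0$. Then also $g_x(y)\neq g_x(z)$, since otherwise (a) would make these two orbits converge at a rate greater than $\lambda_i$. Comparing the displayed limits for the base points $x$ and $y$ proves the first part of (b). It follows that $g_x$ and $g_y$ define proportional pseudo-metrics on $W^i(x)$, which gives the second part. Statement (c) follows from (a) and the finiteness of $I_i$.

{\bf Proof of (d).} Let $\zeta(x)=\xi(x)\cap W^{i-1}(x)$. This is the partition of each atom $\xi(x)$ into the level sets of $g_x$. Put $\Sigma(x,s)=\{y\in\xi(x):|g_x(y)|\le e^{-s}\}$ and
\[
u(x,s)=-\log\mu_x^\xi(\Sigma(x,s)),\qquad
J(x,s)=-\log\frac{\mu_x^\xi\big(\Sigma(x,s)\cap(f^{-1}\xi)(x)\big)}{\mu_x^\xi(\Sigma(x,s))}.
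\]
We apply the differentiation lemma \cite[Lemma 4.1.3]{LY1} in each atom of $\xi$, with the real function $g_x$ and the partition $f^{-1}\xi$, which has finite conditional entropy. It says that $\sup_sJ(\cdot,s)$ is integrable and that, almost everywhere,
\[
J(x,s)\to J(x):=-\log\mu_x^\zeta\big((f^{-1}\xi)(x)\big)\qquad\text{as }s\to\infty .
\]

Modulo null sets, an atom of $\zeta$ contains only countably many atoms of $\xi_{i-1}$, because these have interior in the leaf. So $k(x)=-\log\mu_x^\zeta(\xi_{i-1}(x))$ is finite almost everywhere. We have $f^{-1}\zeta=\zeta\vee f^{-1}\xi$. Computing $\mu_x^\zeta((f^{-1}\xi_{i-1})(x))$ through $f^{-1}\zeta$ and through $\xi_{i-1}$ gives $J+k\circ f=k+I_{i-1}$. Hence $\int J\,d\mu=\int I_{i-1}\,d\mu$.

By (c) and the invariance of $\mu$,
\[
u(x,s)=I_i(x)-J(x,s)+u(fx,s-r_i(x)).
\]
Put $s_n=\sum_{j<n}r_i(f^jx)$. Iterating this identity and using $u\geq0$ gives
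\[
u(x,s_n)\geq\sum_{j<n}\big(I_i(f^jx)-J(f^jx,s_n-s_j)\big).
\]
Here $s_n-s_j\geq(n-j)\lambda_i/2$. By Maker's ergodic theorem \cite{Mak} and \eqref{LYformula}, the right hand side equals $n\lambda_i\gamma_i+o(n)$ almost surely. Since $s_n=n\lambda_i+o(n)$, we conclude that $\liminf_{s\to\infty}u(x,s)/s\geq\gamma_i$, which is (d). \qed

\end{document}
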